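# Scaling limits of the two-dimensional KPZ equation at fixed coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-dimensional delta-Bose gas describes the moments of the stochastic heat equation when the coupling constant is tuned to zero at the critical rate. This paper leaves the coupling fixed. For the two-dimensional KPZ equation with spatially smooth, finite-range noise of any strength, we prove that the rescaled point-to-point height field is tight as the time scale tends to infinity. Every limit point is a continuous, non-Gaussian random directed metric with independent increments, Galilean invariance and spatial mixing. Moreover, the KPZ scaling relation holds up to constants at all times. The main estimate shows that the fluctuations grow by a power across every range of scales. Uniqueness of the limit is left open.

## 1. Introduction

Our goal is to construct large-scale limits of the two-dimensional Kardar–Parisi–Zhang (KPZ) equation [21] without weakening its noise. Let $\xi$ be a white noise on $\mathbb R\times\mathbb R^2$. Fix $\beta>0$ and a radial function $0\le\phi\in C_c^\infty(\mathbb R^2)$ with $\int\phi=1$. The equation is
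$$\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\,\phi*\xi-\tfrac12\beta^2\|\phi\|_2^2. \tag{1.1}$$
Its solution is $h(t,y)=\log\int e^{h(0,x)}Z_{0,t}(x,y)\,dx$, where $Z$ is the continuous version of the Feynman–Kac kernel
$$Z_{s,t}(x,y)=P_{t-s}(y-x)\,\mathbf E[e^{H(X)}],\qquad H(X)=\beta\int_s^t\!\!\int\phi(X_r-z)\,\xi(dr,dz)-\tfrac12\beta^2\|\phi\|_2^2(t-s).$$
Here $P_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$, and under $\mathbf E$ the path $X$ is a Brownian bridge from $(s,x)$ to $(t,y)$. The **polymer measure** $\langle\cdot\rangle_T$ is the law of Brownian motion on $[0,T]$ from the origin, reweighted by $e^{H}$. We write $\mathbb Q_T$ for the joint law of the noise and the polymer.

For $h(0,\cdot)=0$, let $\gamma=\lim_{t\to\infty}\mathbb Eh(t,0)/t$, and let $\varsigma(T)$ be the standard deviation of $h(T,0)$. We study
$$\mathcal L_T(s,x;t,y)=\frac{\log Z_{Ts,Tt}\big(\sqrt{T\varsigma(T)}\,x,\sqrt{T\varsigma(T)}\,y\big)-\gamma T(t-s)}{\varsigma(T)}. \tag{1.2}$$
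The main result, Theorem 3.1, states that these fields are tight and that all their limit points are nontrivial random directed metrics. The limits play the role in dimension $2+1$ that the directed landscape [13] plays in dimension $1+1$.

A lower bound on $\varsigma(T)$ by a power of $T$ would not suffice for this. We need the fluctuations at time scale $\delta T$ to be small compared with $\varsigma(T)$, uniformly in $T$ and with good tails. The proof has three stages.

- The two-body bound state of the planar Bose gas forces the distance between $\log Z$ and $\gamma t$ to grow faster than $\log t$. This makes entropy negligible.
- If the growth is slow over a long range of scales, then the polymer spends a positive fraction of its time in a sparse set that can be recognized from the future noise.
- Testing $\log Z$ against the noise on that set shows that the growth was not slow. To restart this argument at large scales, we replace the white noise by indicators of large local gains.

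**Remainder of this paper.** Section 2 discusses earlier work. Section 3 states and proves the main theorem, using two propositions that are proved in Sections 4 and 5.

**Frequently used notation.** Constants $c,C\in(0,\infty)$ are absolute, and constants $K$ may depend on $\beta$ and $\phi$. Unless indexed, they can change from line to line. We use the Orlicz norm $\|Y\|=\inf\{b>0:\mathbb Ee^{|Y|/b}\le2\}$. The *slab* $[s,t]$ is the restriction of $\xi$ to $[s,t]\times\mathbb R^2$. Finally, $\Box_x=x+[-\frac12,\frac12)^2$, and $[x]\in\mathbb Z^2$ is defined by $x\in\Box_{[x]}$.

## 2. Earlier work and motivations

The $N$-th moments of $Z$ form the semigroup of the Bose gas Hamiltonian
$$\mathcal H_N=-\tfrac12\sum_j\Delta_j-\beta^2\sum_{i<j}(\phi*\phi)(x_i-x_j).$$
When the range of $\phi$ and the coupling vanish at the critical rate, $\mathcal H_N$ becomes the delta-Bose gas [17]. Its stochastic motions are constructed by Chen [11], whose paper is our starting point, and its large-$N$ energy is determined by Frank and Seiringer [16]. Integer moments are dominated by rare noise, however. The typical height corresponds to a particle number tending to zero; see Theorem 3.1 (4°).

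The limits of (1.1) known to us all have vanishing coupling. They are Gaussian below the critical window [8]. Within the window one finds the stochastic heat flow [9] and the critical KPZ process [5]. Beyond it, there are sharp estimates of the free energy and of local extinction for lattice polymers [6, 7, 22].

The relation $\chi=2\xi-1$ between the fluctuation and wandering exponents is proved in [3, 10], assuming that the exponents exist in a strong sense. The work closest to ours is by Basu, Sidoravicius and Sly [4], who prove concentration and scaling relations up to constants for rotationally invariant first-passage percolation in the plane. We borrow their strategy of finding scales at which tails and typical fluctuations are comparable and then bounding the gaps between such scales. Their model has one transversal dimension, where the Wehr–Aizenman variance bound [28] yields a power. With two transversal dimensions that bound is marginal. For the difficulty of lower bounds in higher dimensions, see [2, 24]. The form of our conclusion resembles the tightness theorem for Liouville first-passage percolation [14].

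Several other ingredients have precedents.

- Lower bounds from submultiplicativity follow the ideas of [1, 12].
- The threshold $2$ in Section 4 is Junk's exponent $1+2/d$ [19].
- Recognizing a polymer by rare local features of the noise is central in Junk and Lacoin [20].
- Ehrhard's inequality is applied to convex functionals in [26], and the resulting convexity is applied to polymers in [23].

## 3. Construction of the scaling limits

**Theorem 3.1.** *Fix $\beta>0$ and $\phi$ as above.*

(1°) *There is an absolute constant $\chi_0>0$ such that, for $h(0,\cdot)=0$ and all $t,\lambda\ge1$,*
$$K^{-1}\lambda^{\chi_0}\le\frac{\varsigma(\lambda t)}{\varsigma(t)}\le K\lambda^{1/2},\qquad\|h(t,0)-\gamma t\|\le K\varsigma(t),\qquad K^{-1}\le\frac{\mathbb E\langle|X_t|^2\rangle_t}{t\,\varsigma(t)}\le K.$$

(2°) *The laws of $\mathcal L_T$, $T\ge1$, are tight in the space of continuous functions on $\{(s,x;t,y):s<t\}$, equipped with locally uniform convergence.*

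(3°) *Let $\mathcal L$ be the limit in law along any sequence $T\to\infty$, and set $\mathcal E(s,x;t,y)=\mathcal L(s,x;t,y)+\frac{|y-x|^2}{2(t-s)}$.*

- (a) *Almost surely, for all $r<s<t$ and all $x,z$,*
$$\mathcal L(r,x;t,z)=\max_y\,[\mathcal L(r,x;s,y)+\mathcal L(s,y;t,z)].$$
- (b) *The fields $\mathcal L(s,\cdot\,;t,\cdot)$ over disjoint intervals $(s,t)$ are independent. The law of $\mathcal E$ is invariant under time shifts, time reversal, isometries of the plane and shears $(t,x)\mapsto(t,x+vt)$.*
- (c) *The field $\mathcal E$ is mixing under spatial translations and is not Gaussian. Each $\mathcal E(s,x;t,y)$ has support unbounded above.*
- (d) *Let $f$ be continuous with at most linear growth, and let $h(0,x)=\varsigma(T)f(x/\sqrt{T\varsigma(T)})$. Along the same sequence, in law and locally uniformly in $t>0$ and $y$,*
$$\frac{h(Tt,\sqrt{T\varsigma(T)}\,y)-\gamma Tt}{\varsigma(T)}\longrightarrow\max_x\,[f(x)+\mathcal L(0,x;t,y)].$$

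(4°) *For $h(0,\cdot)=0$, let $\Lambda(p)=\limsup_{T\to\infty}T^{-1}\log\mathbb Ee^{ph(T,0)}$. For all large $t$ and $p=1/\varsigma(t)$,*
$$K^{-1}\le t\,(\Lambda(p)-\gamma p)\le K.$$

**Remark 3.2.** The last estimate in (1°) is the KPZ scaling relation. In (4°), $-\Lambda(N)$ is the ground state energy of $\mathcal H_N$ for integers $N$. We do not prove that the limit is unique or that $\log\varsigma(t)/\log t$ converges. The constants are not uniform as $\beta\to0$, so the delta-interaction limit itself is not covered.

### 3.1. Preliminary tools

Set
$$W_{s,t}=e^{-\gamma(t-s)}Z_{s,t},\qquad\ell_{s,t}(x,y)=\log\frac{W_{s,t}(x,y)}{P_{t-s}(y-x)},\qquad F_t=\log\int W_{0,t}(0,y)\,dy,$$
$$L_{s,t}(x,y)=\log\iint_{\Box_x\times\Box_y}W_{s,t},\qquad M_{s,t}(x)=\max_{y\in\mathbb Z^2}L_{s,t}(x,y),\qquad U_t(\rho)=\sup_{|x|,|y|\le\rho}\ell_{0,t}(x,y).$$
Abbreviate $\ell_t=\ell_{0,t}(0,0)$, $M_t=M_{0,t}(0)$ and $a(t)=\mathbb EF_t$. By time reversal, $F_t$ has the law of $h(t,0)-\gamma t$ for $h(0,\cdot)=0$. We work with the scales
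$$D(t)=1\vee\sup_{s\le t}\mathbb E|\ell_s|,\qquad\sigma(t)=1\vee\sup_{s\le t}\|\ell_s\|,\qquad w(t)=\sqrt{t\sigma(t)}.$$
Then $D\le\sigma$. The functions $a,D,\sigma$ are continuous, because all exponential moments are locally bounded in time (see the proof of Lemma 3.3).

**Shears.** For a deterministic Lipschitz path $\eta$, the field $\xi(r,\cdot+\eta_r)$ is again a white noise. Taking $\eta$ affine shows that the law of $\ell$ is shear invariant. In particular, $\ell_{s,t}(\cdot,\cdot)$ is stationary on $\mathbb R^4$. If $\eta_0=0$, Girsanov's theorem gives
$$\log\Big\langle\exp\int_0^T\dot\eta\cdot dX\Big\rangle_T=F_T^\eta-F_T+\frac12\int_0^T|\dot\eta|^2,\qquad F_T^\eta\overset d=F_T. \tag{3.1}$$
If also $\eta_T=0$, the same identity holds for the polymer pinned at $X_T=0$, with $\ell_T$ in place of $F_T$.

By Jensen's inequality, $a$ is superadditive, $\mathbb E\ell_t^-$ is subadditive, $\gamma\le0$, and $F_t\ge\int P_t(y)\ell_{0,t}(0,y)\,dy$. Since $a(t)=o(t)$, it follows that
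$$-D(t)\le\mathbb E\ell_t\le a(t)\le0,\qquad\mathbb E|F_t|\le2D(t),\qquad D(t)\le4(t/s)D(s)\quad(s\le t). \tag{3.2}$$
Take $\dot\eta=\pm ve_j1_{[0,s]}$ in (3.1), with $v=\sqrt{D(T)/T}$. The inequality $v\langle|Y|\rangle\le\log\langle e^{vY}+e^{-vY}\rangle$ then gives
$$\mathbb E\langle|X_s|\rangle_T\le C\sqrt{TD(T)},\qquad s\le T. \tag{3.3}$$

**Gluing.** Let $\nu$ be a random probability measure on $\mathbb R^4$ determined by the noise outside the slab $[s,s+r]$. Then
$$\log\int e^{\ell_{s,s+r}}\,d\nu\ge-E,\qquad E=\int|\ell_{s,s+r}|\,d\nu.$$
The *gluing error* $E$ has conditional mean at most $D(r)$ given the outside noise, and $\|E\|\le\|\ell_r\|$. Consequently, if $f,g\ge0$ and $\Gamma\subset\{|x-y|\le\rho\}$ are determined by the outside noise,
$$\log\iint f(x)W_{s,s+r}(x,y)g(y)\ge\log\iint_\Gamma f(x)g(y)-\frac{\rho^2}{2r}-\log(2\pi r)-E. \tag{3.4}$$
Here $f$ or $g$ may be a point mass, and the argument applies to several slabs at once. In particular, for $y\in\mathbb Z^2$ determined by the slab $[0,t]$,
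$$M_{t+1+s}\ge L_{0,t}(0,y)+M_{t+1,t+1+s}(y)-E', \tag{3.5}$$
where $E'\ge0$ has conditional mean at most $K_0=3+D(1)$ given the noise outside $[t,t+1]$.

We also use a consequence of Fubini's theorem. For a deterministic probability measure $\nu$,
$$\inf_x\mathbb P(Y_x\ge u)\ge\kappa\quad\Longrightarrow\quad\mathbb P\Big(\log\int e^{Y_x}\nu(dx)\ge u+\log\frac\kappa2\Big)\ge\frac\kappa2. \tag{3.6}$$

**Lemma 3.3.** (1°) *For $t>0$, $\big\|\sup_{\Box_0\times\Box_0}|\ell_{0,t}|\big\|\le K(t+\sqrt t)$.*

(2°) *For $t\ge1$ there is $R\ge0$, determined by the slab $[0,t]$, such that $\mathbb Ee^{R/8}\le Kt$ and, for all $x,y$,*
$$\log W_{0,t}(x,y)\le L_{0,t}([x],[y])+R+C\log(1+|x|+|y|).$$
*Likewise, $g(x)=\int W_{0,t}(x,y)\,dy$ satisfies $\log g(x)\le\log\int_{\Box_{[x]}}g+R+C\log(1+|x|)$.*

**Proof.** Write the bridge as a straight line plus a bridge from $0$ to $0$. A first derivative of $\ell_{0,t}$ is then a Gibbs average $\langle V\rangle$, where for each fixed bridge $(H,V)$ is Gaussian and $V$ is centered with variance at most $Kt$. For $|\lambda|\ge1$, the Jensen and Cauchy–Schwarz inequalities give
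$$\mathbb Ee^{\lambda\ell_t}\le e^{K\lambda^2t},\qquad\mathbb Ee^{\lambda\langle V\rangle}\le\mathbb E\big[\mathbf Ee^{H+\lambda V}/\mathbf Ee^H\big]\le e^{K\lambda^2t}.$$
Take $|\lambda|=1\vee t^{-1/2}$. By Morrey's embedding $W^{1,8}\subset C^{1/2}$ in $\mathbb R^4$, the $C^{1/2}$-norm $N_z$ of $\ell_{0,t}$ on the unit cube at $z\in\mathbb Z^4$ satisfies $\|N_z\|\le K(t+\sqrt t)$. This proves (1°).

For $t\ge1$, the variable $N=1+\sum_z(1+|z|)^{-5}N_z$ has mean at most $Kt$. Every point of the cube at $z$ lies in a subcube of side $cN^{-2}(1+|z|)^{-10}$ on which $\log W_{0,t}$ varies by at most $1$. Integrating over this subcube proves the first bound in (2°), with $R=C+8\log N$. The same argument applies to $g$. ∎

**Lemma 3.4.** *Let $1\le r\le t$ and $\rho\ge1$.*

(1°) $\|U_t(\rho)^+\|\le C\sigma(t+2r)+C\rho^2/r+K\log(2\rho t)$.

(2°) *Suppose that $D(r)\le d\le\rho^2/r$ and $\mathbb P(U_t(\rho)\ge-u)\ge\kappa$. With $\kappa'=c\kappa(rd/\rho^2)^2$,*
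$$\mathbb P\big(\ell_{t+2r}\ge-u-Cd-K\log(2\rho t/\kappa')\big)\ge\kappa'.$$

**Proof.** Realize $U_t(\rho)$ in the slab $[r,r+t]$. Apply Lemma 3.3 (2°) at a maximizer, and glue its two unit squares to the origin through the slabs $[0,r]$ and $[r+t,t+2r]$. This gives
$$U_t(\rho)\le\ell_{t+2r}+C\rho^2/r+C\log(2\rho t)+R+E_1+E_2, \tag{3.7}$$
and (1°) follows.

For (2°), a covering argument and stationarity give $\mathbb P(U_t(\sqrt{rd})\ge-u)\ge4\kappa'$. Apply (3.7) with radius $\sqrt{rd}$. Given the middle slab, $E_1+E_2\le4d$ with probability at least $1/2$. Also, $\mathbb P(R>8\log(Kt/\kappa'))\le\kappa'$. ∎

**Convexity and monotonicity.** Each logarithm of a partition function below, and each maximum of such logarithms, is convex along Cameron–Martin shifts of $\xi$. It is nondecreasing along nonnegative shifts, since $\phi\ge0$. Its conditional expectation given the integrals of $\xi$ over finitely many disjoint boxes is therefore a convex, nondecreasing function of independent Gaussians.

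By martingale convergence, two classical results apply. Harris' inequality [18] states that nondecreasing square-integrable functionals are nonnegatively correlated. Ehrhard's inequality [15] implies that for a convex functional $Y$, the map $u\mapsto\Phi^{-1}(\mathbb P(Y\le u))$ is concave, where $\Phi$ is the normal distribution function. Equivalently, $Y\overset d=\varphi(\zeta)$ with $\zeta$ standard normal and $\varphi$ convex and nondecreasing.

**Lemma 3.5.** *Let $Y$ be such a functional and $b>0$. If $\mathbb EY^-\ge2b$ and $\mathbb P(Y\ge-b)\ge\kappa$ with $0<\kappa\le1/2$, then $\mathbb P(Y\ge\lambda b)\ge\kappa^{C\lambda^2}$ for all $\lambda\ge1$.*

**Proof.** Let $x=\sqrt{2\log(1/\kappa)}\ge1$, so that $\varphi(x)\ge-b$. By convexity,
$$2b\le\mathbb EY^-\le b+\varphi'(x)\,\mathbb E(x-\zeta)^+\le b+2x\varphi'(x).$$
Hence $\varphi((2\lambda+3)x)\ge\lambda b$. ∎

The next lemma shows that an available gain forces a later loss. Put
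$$m(t)=K_0\vee\sup_{1\le s\le t}\mathbb EM_s^-.$$
By Jensen's inequality, $m(t)\le D(t)+K\log(2t)$.

**Lemma 3.6.** *If $s\ge1$ and $\mathbb P(M_s\ge u)\ge\kappa>0$, then $u\le12\,m(6s/\kappa)$.*

**Proof.** We may assume that $u>0$ and $\kappa=\mathbb P(M_s\ge u)$. Let $N=\lceil1/\kappa\rceil$, $t_j=j(s+1)$ and $m=m(6s/\kappa)$. Let $y_j$ attain the maximum in $M_{t_j}$. For $1\le j\le N$, say that attempt $j$ succeeds if $M_{t_j+1,t_{j+1}}(y_j)\ge u$. This has probability $\kappa$, independently of the earlier noise.

Let $\tau=t_{j+1}$ if the first success is attempt $j$, and $\tau=t_{N+1}$ if there is none. By (3.5),
$$\mathbb EM_\tau\ge u/2-N\kappa(m+K_0)-m\ge u/2-5m.$$
Now repeat this procedure $n$ times, each time after a unit slab and from the last maximizing square. Then continue with a free endpoint up to time $T=n(t_{N+1}+1)$. Gluing and Jensen's inequality give
$$0\ge a(T)\ge n(\mathbb EM_\tau-K_0)+\inf_{r\le T}a(r).$$
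The infimum is $o(n)$, so $\mathbb EM_\tau\le K_0\le m$. ∎

The last two tools are proved in Sections 4 and 5, using only the material above.

**Proposition 3.7.** $D(t)/\log t\to\infty$ *as* $t\to\infty$.

For an event $\mathcal A$, let $\mathcal A(s,z)$ be the event that $\xi(s+\cdot,z+\cdot)$ belongs to $\mathcal A$.

**Proposition 3.8.** *There are absolute constants $c_1,\varepsilon_1\in(0,1/4]$ and $A_1$, and a constant $K_2$, with the following property. Let $t_0\ge1$, $S\ge K_2$, $T\in[t_0e^S/4,t_0e^S]$ and $d_0\ge D(t_0)+K_2\log T$. Suppose that*
$$a(T)\le a(T-t)+144D(t)\qquad(t_0\le t\le T), \tag{3.8}$$
$$D(t_0e^{\varepsilon_1S})\ge A_1d_0,\qquad D(t_0e^S)\le e^{\varepsilon_1S}d_0. \tag{3.9}$$
*Then there is an event $\mathcal A$, determined by the noise at positive times, such that $\mathbb P(\mathcal A)\le e^{-c_1S}$ and*
$$\frac2T\int_0^{T/2}\mathbb Q_T\big(\mathcal A(s,z)\text{ holds whenever }|z-X_s|\le\sqrt{t_0d_0}\big)\,ds\ge c_1.$$

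### 3.2. Exponential moments and local gains

By Proposition 3.7 and Lemma 3.3, $K^{-1}\log(2t)\le D(t)\le\sigma(t)\le Kt$ for $t\ge1$.

**Lemma 3.9.** (1°) *There is $K_1$ such that, for $4\le r\le t$ and $Y\in\{\ell_t,F_t,U_t(w(t))\}$,*
$$\mathbb E\exp\frac{|Y|}{K_1\sigma(r)}\le e^{K_1t/r}.$$
*In particular, $\sigma(t)\le K(t/r)\sigma(r)$ and $\|Y\|\le K\sigma(t)$.*

(2°) *For $s\ge1$ and $1/\sigma(s)\le p\le1$, we have $\mathbb Ee^{pU_s(w(s))}\ge c\,\sigma(s)^{-p}$.*

**Proof.** Let $s,b\ge1$, $\rho=\sqrt{sb}$ and $0<p\le1$. Put
$$\Theta_k=\sup_{|x|\le\rho}\Big(\int W_{0,ks}(x,y)\,dy\ \vee\ \sup_yW_{0,ks}(x,y)\Big).$$
Tile the plane by squares of side $\rho$, and decompose according to the squares visited at times $js$. A step between squares whose indices differ by $z\in\mathbb Z^2$ contributes at most $b\exp(-b((|z|-2)^+)^2/2)$ times a copy of $e^{U_s(\rho)}$. Different slabs are independent and $x\mapsto x^p$ is subadditive. Therefore
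$$\mathbb E\Theta_k^p\le C\big[Cb^p(1+(pb)^{-1})\,\mathbb Ee^{pU_s(\rho)}\big]^k. \tag{3.10}$$
The left side is at least $e^{pa(ks)}=e^{o(k)}$, so the bracket is at least $1$. Taking $b=\sigma(s)$ proves (2°).

For (1°), take $k=\lceil3t/r\rceil$, $s=t/k\in[r/4,r/3]$ and $b=\sigma(r)$. Lemma 3.4 (1°) gives $\|U_s(\rho)^+\|\le Kb$, so the bracket is bounded for $p=1/(Kb)$. This bounds $\mathbb Ee^{pF_t}$ and $\mathbb Ee^{p\ell_t}$ by $e^{Kt/r}$. Jensen's inequality gives
$$\mathbb Ee^{-pF_t}\le\mathbb Ee^{-p\ell_t}\le(\mathbb Ee^{-p\ell_s})^k\le2^k.$$
Hence $\sigma(t)\le K(t/r)\sigma(r)$.

Finally, $U_t(w(t))\ge\ell_t$. It is also at most $2\sigma(t)+\log(2\pi t)$ plus the maximum of $K(t/r)^2$ copies of $\log\Theta_k$. This proves the remaining bound. ∎

Define $\ell^{[\lambda]}_{s,t}$ and $L^{[\lambda]}_{s,t}$ by keeping only the bridges that stay within distance $\lambda w(t-s)$ of the linear path between their endpoints.

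**Lemma 3.10.** $\mathbb P(\ell_t-\ell_t^{[\lambda]}>\log2)\le C/\lambda$ *for all $t,\lambda>0$.*

**Proof.** Let $\langle\cdot\rangle$ be the polymer pinned at $X_t=0$. For each dyadic subinterval $J$ of $[0,t]$ of length $r=2^{-k}t$, let $N_J$ be the value of $X$ at the midpoint minus the average of its values at the ends. Apply the pinned form of (3.1) to the tent functions on $J$. With $\eta$ ranging over $2^{k+2}$ shears, we get
$$v\,\mathbb E\big\langle\max_J|N_J|_\infty\big\rangle\le(k+2)\log2+\mathbb E\max_\eta(\ell_t^\eta-\ell_t)+rv^2/8\le C(k+1)\sigma(t)+rv^2/8.$$
Choose $v=\sqrt{\sigma(t)/r}$ and sum over $k$. Then $\mathbb E\langle\sup|X|\rangle\le Cw(t)$, and Markov's inequality completes the proof. ∎

Let $A_0=A_0(\beta,\phi)$ be a large constant, fixed in the next proof. For $n\ge4$, call $t$ **$n$-regular** if $\|\ell_t\|=\sigma(t)$ and $\sigma(t/n)\le\sigma(t)/A_0$.

**Proposition 3.11.** *For all $n\ge4$ and $u>0$ there are $\kappa>0$ and $\lambda\ge1$ such that every sufficiently large $n$-regular $t$ satisfies*
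$$\mathbb P(\ell_t\ge u\sigma(t))\ge\kappa,\qquad\mathbb P\big(L^{[\lambda]}_{0,t}(0,0)\ge u\sigma(t)\big)\ge\kappa.$$

**Proof.** Write $\sigma=\sigma(t)$, $r=t/n$, $s=t-2r$ and $p=A_0/(2K_1\sigma)$. Since $s\ge t/2$, we have $\sigma(s)\ge\sigma/K$. For large $A_0$ and then large $t$, Lemma 3.9 shows that $U=U_s(w(s))$ satisfies $\mathbb Ee^{pU}\ge c$ and $\mathbb Ee^{2pU}\le e^{K_1n}$. By the Paley–Zygmund inequality,
$$\mathbb P(U\ge-C/p)\ge ce^{-K_1n}.$$
Apply Lemma 3.4 (2°) with $d=\sigma/A_0$. Its logarithmic term is $o(\sigma)$. So we can fix $A_0$, independently of $n$, such that for large $n$-regular $t$,
$$\mathbb P(\ell_t\ge-\sigma/10)\ge\kappa_n>0,\qquad\mathbb Ee^{2|\ell_t|/\sigma}\le e^{K_1n}. \tag{3.11}$$

Write $\ell_t/\sigma\overset d=\varphi_t(\zeta)$. Then $\varphi_t(x_0)\ge-1/10$ for some $x_0=x_0(n)$. If the first assertion fails, then along a sequence of such $t$ we have $\varphi_t(x_t)\le u$ with $x_t\to\infty$. By convexity, $\varphi_t-\varphi_t(x_0)\to0$ locally uniformly. Along a subsequence, $\varphi_t(\zeta)$ therefore tends to a constant $b\ge-1/10$.

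The uniform integrability in (3.11) now gives $b\le0$, by (3.2). It also gives $e^{|b|}=2$, because $\|\ell_t\|=\sigma$. This is a contradiction.

The second assertion follows from the first with $u+1$ in place of $u$, Lemma 3.10 and (3.6). ∎

### 3.3. Growth across every range of scales

**Theorem 3.12.** *There is an absolute $\chi_0\in(0,1/2)$ such that $\sigma(\lambda t)\ge K^{-1}\lambda^{\chi_0}\sigma(t)$ for all $t,\lambda\ge1$.*

**Proof.** Put $\varepsilon=\varepsilon_1\wedge(c_1/4)$. Given $T_1$, let $T'$ minimize $a(t)-2D(T_1)t/T_1$ over $[0,T_1]$. By (3.2),
$$T'\ge T_1/2,\qquad a(T')\le a(T'-t)+8D(t)\quad(0<t\le T'). \tag{3.12}$$

**Step 1 (Starting at the unit scale).** We show that $\sigma(e^S)\ge e^{\varepsilon S}$ for large $S$. Suppose not, and take $t_0=1$, $T_1=e^S$, $T=T'$ and $d_0=D(1)+K_2S$. By Proposition 3.7, the hypotheses of Proposition 3.8 hold.

Let $\rho=Cw(T)$, with $C$ so large that (3.3) gives $\mathbb Q_T(|X_s|>\rho/2)\le c_1/2$. The integrand
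$$\psi(s,z)=1_{\mathcal A(s,z)}1_{\{0\le s\le T/2,\ |z|\le\rho\}}$$
is adapted in reversed time. Its Itô integral $N$ against $\xi$ satisfies $\mathbb EN^2\le CT^2\sigma(T)e^{-c_1S}$. The Malliavin derivative of $F_T$ at $(s,z)$ is $\beta\langle\phi(X_s-z)\rangle_T$. By the duality between this derivative and the Itô integral [25, Section 1.3],
$$\mathbb E[F_TN]=\beta\,\mathbb E\iint\langle\phi(X_s-z)\rangle_T\,\psi(s,z)\,dz\,ds\ge c\beta T.$$
Since $\mathbb EF_T^2\le K\sigma(T)^2$, we obtain $\sigma(T)^3\ge e^{c_1S}/K$. This is a contradiction for large $S$.

**Step 2 (Restarting at a regular scale).** We show that for each $n$ and each sufficiently large $S$,
$$\sigma(t_0e^S)\ge e^{\varepsilon S}\sigma(t_0)\quad\text{for all sufficiently large $n$-regular }t_0. \tag{3.13}$$
Suppose not. Write $\sigma_0=\sigma(t_0)$ and $w_0=w(t_0)$, and take $T_1=t_0e^S$, $T=T'-3t_0$ and $d_0=2\sigma_0$. Since $S$ is fixed before $t_0$, every term $K\log T$ below is at most $\sigma_0$.

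We check the hypotheses of Proposition 3.8. Superadditivity gives $a(T)\le a(T')+D(3t_0)$, so (3.12) and (3.2) imply (3.8). Proposition 3.11 with large $u$ and Lemma 3.6 give the first condition in (3.9) when $S$ is large in terms of $n$. The second condition holds by assumption. Let $\mathcal A$ be the resulting event.

Write $F=F_{T'}$. For $s\in(0,T/2]$, let $\mathcal G_s$ be generated by the noise outside $[s,s+3t_0]$, and set
$$f=W_{0,s}(0,\cdot),\qquad g=\int W_{s+3t_0,T'}(\cdot,y)\,dy,\qquad G=\log\int fg.$$
Deleting the slab $[s,s+3t_0]$ produces a white noise. For that noise, $G$ is $F_T$, and $\mu=e^{-G}fg$ is the law of $X_s$ under the polymer measure.

Apply (3.4) with $\Gamma=\{[x]=[y]\}$, followed by Lemma 3.3 (2°) for $g$ and Jensen's inequality. This gives
$$\mathbb E[F\mid\mathcal G_s]\ge G-C\sigma_0-R-C\int\log(1+|x|)\,\mu(dx).$$
By (3.3), the last two terms have mean at most $K\log T$. By (3.12), $\mathbb EF-\mathbb EG\le C\sigma_0$. Therefore
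$$\mathbb E\big|\mathbb E[F\mid\mathcal G_s]-G\big|\le C\sigma_0. \tag{3.14}$$

Let $C_*$ be a large absolute constant and $\rho=C_*w(T)$. Call $z\in w_0\mathbb Z^2$ *exposed* at time $s$ if $|z|\le\rho$, the event $\mathcal A(s+3t_0,z)$ holds, and some unit square $\Box$ in the ball of radius $2w_0$ about $z$ satisfies
$$\log\int_\Box f+\log\int_\Box g\ge\mathbb E[F\mid\mathcal G_s]-C_*\sigma_0.$$
This property is $\mathcal G_s$-measurable.

To find an exposed site, sample $X_s$ from $\mu$, and take $\Box=\Box_{[X_s]}$ and the site $z$ nearest to $X_s$. There are at most $KT^2$ unit squares within distance $\rho$ of the origin. So on $\{|X_s|\le\rho/2\}$, apart from probability $o(1)$, we have $\mu(\Box)\ge T^{-3}$ and $\sup_\Box g\le T^K\int_\Box g$. The left side of the last display is then at least $G-\sigma_0$.

Thus Proposition 3.8, (3.3) and (3.14) show that an exposed site exists with probability at least $c_1/2$, on average over $s\in(0,T/2]$. Hence there is an arithmetic progression $\mathcal T\subset(0,T/2]$ of spacing $3t_0$ with
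$$\sum_{s\in\mathcal T}\mathbb P(\text{some site is exposed at time }s)\ge ce^S. \tag{3.15}$$

Now define the local gains
$$\mathcal B_{s,z}=\big\{L^{[\lambda]}_{s+t_0,s+2t_0}(z,z)\ge u\sigma_0\big\}.$$
At an exposed site, gluing through the two remaining slabs of length $t_0$ gives
$$\mathbb E[F\mid\mathcal G_s,\mathcal B_{s,z}]\ge\mathbb E[F\mid\mathcal G_s]+(u-C)\sigma_0.$$
Fix $u=C+1$, and take $\kappa,\lambda$ from Proposition 3.11. They do not depend on $S$. Then $\operatorname{Cov}(F,1_{\mathcal B_{s,z}}\mid\mathcal G_s)$ is at least $\kappa\sigma_0$ at exposed sites, and is nonnegative at all sites by Harris' inequality. Put
$$N=\sum_{s\in\mathcal T}\ \sum_{z\in w_0\mathbb Z^2,\,|z|\le\rho}1_{\mathcal A(s+3t_0,z)}\big(1_{\mathcal B_{s,z}}-\mathbb P(\mathcal B_{s,z})\big).$$
By (3.15), $\mathbb E[FN]\ge c\kappa\sigma_0e^S$.

The inner sums are martingale differences in reversed time. Moreover, $\mathcal B_{s,z}$ and $\mathcal B_{s,z'}$ are independent if $|z-z'|>3\lambda w_0$. Hence
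$$\mathbb EN^2\le C\lambda^2e^S(\rho/w_0)^2e^{-c_1S}\le C\lambda^2e^{(2+\varepsilon-c_1)S}.$$
Since $\mathbb EF^2\le Ke^{2\varepsilon S}\sigma_0^2$, the Cauchy–Schwarz inequality gives $\kappa^2\le K\lambda^2e^{(3\varepsilon-c_1)S}$. This fails for large $S$, which proves (3.13).

**Step 3 (Iteration).** Let $t_i$ be the first time at which $\sigma=A_0^i$, and let $n=A_0^{2/\varepsilon}$. Call $i$ good if $t_i\le nt_{i-1}$. In that case $t_i$ is $n$-regular. By Step 1, there are infinitely many good indices.

Fix a large $S$ and a large good $i$. If no good $j$ had $t_j\in(t_i,t_ie^S]$, then
$$\sigma(t_ie^S)\le A_0^{1+S/\log n}\sigma(t_i)=A_0e^{\varepsilon S/2}\sigma(t_i),$$
contrary to (3.13). Therefore
$$[t/K,t]\text{ contains an $n$-regular time for every large }t. \tag{3.16}$$
By (3.13), (3.16) and Lemma 3.9, for one sufficiently large $S$ we have $\sigma(te^S)\ge e^{\varepsilon S/2}\sigma(t)$ for all large $t$. Iteration proves the theorem with $\chi_0=\varepsilon/2$. ∎

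### 3.4. Tightness

We normalize by $\sigma=\sigma(T)$ instead of $\varsigma(T)$ in (1.2) until the two are shown to be comparable. Write $w=w(T)$ and $\mathcal E_T(s,x;t,y)=\ell_{Ts,Tt}(wx,wy)/\sigma$.

For $r>0$ and $0<\delta\le1/8$, we first claim that
$$\Xi_{r,\delta}=\sup_z\big(\ell_{0,r}(0,z)-\delta|z|^2/r\big)^+\quad\text{satisfies}\quad\|\Xi_{r,\delta}\|\le K\hat\sigma(r)\log(1/\delta), \tag{3.17}$$
where $\hat\sigma(r)=(1\wedge\sqrt r)\sigma(r)$. Tile the plane by squares of side $w(r)$ if $r\ge4$, and of side $\sqrt r/2$ otherwise. By Lemmas 3.9 and 3.3, the supremum of $\ell_{0,r}(0,\cdot)$ on each square has norm at most $K\hat\sigma(r)$. Summing over the squares gives $\mathbb E\exp(\Xi_{r,\delta}/K\hat\sigma(r))\le K/\delta$, which proves (3.17). Note also that $\hat\sigma(\delta T)\le K\delta^{\chi_0}\sigma$ by Theorem 3.12.

Fix a compact set of rescaled arguments, on which $K$ may now depend. Consider starting points with $|s_1-s_2|\le\delta^2T$ and $|x_1-x_2|\le\delta^2w$, where $\delta$ is small, and a common endpoint $(t,y)$. Put
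$$s=s_1+\delta T,\quad r_i=s-s_i,\quad k_i(z)=e^{-|z-x_i|^2/2r_i},\quad g=W_{s,t}(\cdot,y),\quad Y_i=\log W_{s_i,t}(x_i,y).$$
With a copy $\Xi$ of $\Xi_{r_1,\delta}$ and a gluing error $E$,
$$Y_1+\log(2\pi r_1)\le\Xi+\log\int k_1^{1-2\delta}g,\qquad Y_2+\log(2\pi r_2)\ge\log\int k_2g-E.$$
We have $|r_2/r_1-1|\le\delta$ and $|z-x_1|^2\ge(1-\delta)|z-x_2|^2-|x_1-x_2|^2/\delta$. Hence $k_1^{1-2\delta}\le e^{\delta\sigma}k_2^{1-4\delta}$. Hölder's inequality gives
$$\int k_2^{1-4\delta}g\le\Big(\int k_2g\Big)^{1-4\delta}\Big(\int g\Big)^{4\delta}.$$
Combining these bounds,
$$Y_1-Y_2\le\Xi+E+2\delta\sigma+4\delta\Big(|Y_2|+\Big|\log\int g\Big|+|\log(2\pi r_2)|\Big).$$
Since $\log\int g\overset d=F_{t-s}$, the right side has norm at most $K\delta^{\chi_0/2}\sigma$.

We may exchange the indices $1$ and $2$, and treat the other endpoint by time reversal. The increments of $\mathcal L_T$ thus obey a Hölder bound in $\|\cdot\|$, uniformly in $T\ge1$. Its one-point norms are also bounded. Kolmogorov's criterion now gives tightness, together with uniform bounds on all moments of local suprema.

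By shear invariance and a union bound over integer shears and translations, it follows that for every compact $J\subset\{s<t\}$,
$$\sup_{(s,t)\in J}\ \sup_{x,y}\frac{|\mathcal E_T(s,x;t,y)|}{1+|x|+|y|}\quad\text{is tight in }T. \tag{3.18}$$

### 3.5. End of the proof of Theorem 3.1

**The limits.** By Skorokhod's theorem, along a subsequence we may assume that $\mathcal L_T\to\mathcal L$ almost surely, and that the variables (3.18) stay bounded for an exhausting sequence of sets $J$. We have $\sigma\to\infty$ and $\sigma^{-1}\log w\to0$. Laplace's method, applied to the semigroup identity for $Z$ and to the formula for $h$, gives (3°)(a) and (d). Property (b) is inherited from $\xi$.

By Lemma 3.10, apart from probability $C/\lambda$, each value of $\mathcal E_T$ is within $1/\sigma$ of a function of the noise in a rescaled region bounded uniformly in $T$. This proves spatial mixing.

Next, for every $u$,
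$$\liminf_{t\to\infty}\mathbb P(\ell_t\ge u\sigma(t))>0. \tag{3.19}$$
Indeed, choose a regular $s\in[t/K,t/2]$ by (3.16), and write $e^{\ell_t}=\mathbf E\,e^{\ell_{0,s}(0,X_s)+\ell_{s,t}(X_s,0)}$. For fixed $X_s$, the second term of the exponent is independent of the first and is at least $-2\sigma(t)$ with probability at least $1/2$. Now apply Proposition 3.11 and (3.6). Thus the one-point laws of $\mathcal E$ have support unbounded above.

It follows that
$$y\mapsto\mathcal E(0,0;1,y)\text{ is not almost surely constant.} \tag{3.20}$$
Otherwise, translations and time reversal would give $\mathcal E(0,x;1,x)=\mathcal E(0,0;1,0)$ for all $x$. By mixing, this variable would be deterministic, contrary to (3.19).

Suppose that $\mathcal L$ were Gaussian. Then the nonnegative variable $\mathcal L(0,0;2,0)-\mathcal L(0,0;1,y)-\mathcal L(1,y;2,0)$ would be deterministic for each $y$. By independence, so would $\mathcal E(0,0;1,y)-\mathcal E(0,0;1,0)$. By stationarity this difference would vanish, contrary to (3.20). This completes (3°).

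**The normalization.** The limit of $F_T/\sigma$ is $\max_y\mathcal L(0,0;1,y)$. It is finite and has unbounded support, so it is not constant. Since this holds for every limit point and $\|F_T\|\le K\sigma$, we get $K^{-1}\le\varsigma(T)/\sigma(T)\le K$.

Along a subsequence on which this ratio tends to $b$, changing the normalization to $\varsigma$ replaces $\mathcal L$ by $b^{-1}\mathcal L(s,\sqrt b\,x;t,\sqrt b\,y)$. This preserves all the stated properties. We have proved (2°), (3°), the lower bound on $\varsigma(\lambda t)/\varsigma(t)$, and the second estimate in (1°).

For the upper bound, let $t\ge4$ and write $F_{\lambda t}/\sigma(t)\overset d=\varphi(\zeta)$. Lemma 3.9 gives $|\varphi(x)|\le K(\lambda+x^2)$. By convexity, $0\le\varphi'(x)\le K(\sqrt\lambda+|x|)$. The Gaussian Poincaré inequality then gives $\operatorname{Var}\varphi(\zeta)\le K\lambda$.

**The scaling relation.** By Jensen's inequality,
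$$\frac{\langle|X_T|^2\rangle_T}{8T}\le\log\big\langle e^{|X_T|^2/8T}\big\rangle_T\le\Xi_{T,1/8}+\log2-F_T.$$
Hence $\mathbb E\langle|X_T|^2\rangle_T\le Kw^2$.

Suppose that $\mathbb E\langle|X_T|^2\rangle_T/w^2\to0$ along a sequence. For a corresponding limit, Laplace's method shows that $0$ maximizes $\mathcal L(0,0;1,\cdot)$ almost surely. By shear invariance and continuity,
$$\mathcal E(0,0;1,y)-\mathcal E(0,0;1,v)\le|y-v|^2/2\qquad\text{for all }y,v.$$
This forces $\mathcal E(0,0;1,\cdot)$ to be constant, contrary to (3.20). The proof of (1°) is complete.

**Small moments.** Let $p=1/\varsigma(t)$. By Theorem 3.12, $p\le1/(K_1\sigma(r))$ for $r=t/K$ with $K$ large. Lemma 3.9 then gives $\Lambda(p)-\gamma p\le K/t$.

Conversely, (3.19), (3.6) and Theorem 3.12 give $\mathbb Ee^{pM_s}\ge2e^{pK_0}$ for $s=Kt$ with $K$ large. Concatenate $j$ copies through unit slabs, and apply the conditional Jensen inequality to the gluing errors. This yields $\mathbb Ee^{pF_{j(s+1)}}\ge2^j$ and proves (4°). ∎

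## 4. Superlogarithmic growth from the two-body bound state

We now prove Proposition 3.7. Let $M^*=\sup_{t\in\mathbb N}M_t$, and let $p_*$ be the supremum of those $p\ge0$ for which
$$\mathbb P(M^*>u+2K_0)\le2e^{-pu}\qquad\text{for all }u>0. \tag{4.1}$$
If $p_*<\infty$, then (4.1) also holds at $p=p_*$. In this section, $K$ may depend on the exponents $p$ and $q$.

Let $p>p_*$. There are $u>0$ and $t_1\in\mathbb N$ with $\mathbb P(\max_{t\le t_1}M_t>u+2K_0)\ge2e^{-pu}$. Restart by (3.5) at the first time this happens. Each gluing error is at most $2K_0$ with conditional probability at least $1/2$. Hence
$$\mathbb P\Big(\max_{t\le j(t_1+1)}M_t\ge ju\Big)\ge e^{-pju}\qquad\text{for all }j.$$
Thus, for every $v\ge1$, there is an integer $t(v)\le Kv$ with
$$\mathbb P(M_{t(v)}\ge v)\ge e^{-pv}/(Kv). \tag{4.2}$$
By Lemma 3.6, $\liminf_{t\to\infty}m(t)/\log t\ge1/(12p)$. It therefore suffices to prove that $p_*=0$.

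**Step 1 ($p_*<2$).** Let $Y_t=e^{L_{0,t}(0,0)}$. If $p_*\ge2$, then $\mathbb P(Y_t>y)\le Ky^{-2}$. Together with $\mathbb EY_t^3\le e^{Kt}$, this gives $\mathbb EY_t^2\le Kt$.

On the other hand, since $\gamma\le0$,
$$\mathbb EY_t^2\ge\big(1_{\Box_0\times\Box_0},\,e^{-t\mathcal H_2}1_{\Box_0\times\Box_0}\big)_{L^2}.$$
In two dimensions, $-\Delta-V$ has a negative eigenvalue for every nonzero $0\le V\in C_c^\infty$ [27]. So there is a normalized $0\le\psi\in C_c^\infty(\mathbb R^4)$ with $(\psi,\mathcal H_2\psi)<0$. Since $\psi\le Ke^{-\mathcal H_2}1_{\Box_0\times\Box_0}$, we get
$$\mathbb EY_{t+2}^2\ge K^{-1}(\psi,e^{-t\mathcal H_2}\psi)\ge K^{-1}e^{-t(\psi,\mathcal H_2\psi)}.$$
This exponential growth is a contradiction.

**Step 2 (Many available sites).** Suppose that $p_*>0$, and fix $0<q<1\wedge p_*$. Set $b_t=\sum_{y\in\mathbb Z^2}\mathbb Ee^{qL_{0,t}(0,y)}$. Average out the slab $[t,t+1]$ by Jensen's inequality, and decompose into unit squares. This gives $b_{t+1+s}\le Kb_tb_s$. Since $b_t\ge e^{qa(t)}=e^{o(t)}$, it follows that $b_t\ge1/K$ for all $t\in\mathbb N$.

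By stationarity of $\ell$ and (4.1),
$$\mathbb Ee^{qL_{0,t}(0,y)}\le K\exp\big(-q((|y|-2)^+)^2/2t\big).$$
Let $\Gamma=\{(t,y)\in\mathbb N\times\mathbb Z^2:t\le T,\ |y|\le\sqrt T\log T\}$. For large $T$,
$$\sum_\Gamma\mathbb Ee^{qL_{0,t}(0,y)}\ge T/K,\qquad\#\Gamma\le CT^2\log^2T.$$
Values of $L$ below $-q^{-1}\log(T\log^3T)$ contribute $o(T)$ to this sum. By (4.1), so do values above $K_3\log T$, where $K_3=2/(p_*-q)$.

By the pigeonhole principle, there are a level $b$ and a set $\Gamma'\subset\Gamma$, whose points are $\log^3T$-separated in the maximum norm, such that
$$-\frac{1+o(1)}q\log T\le b\le K_3\log T,\qquad\sum_{\Gamma'}\mathbb P(L_{0,t}(0,y)\ge b)\ge T^{1-o(1)}e^{-qb}. \tag{4.3}$$

**Step 3 (Independent attempts).** Fix $K_4$ with $p_*K_4\ge5+qK_3$. Let $v=K_4\log T$ and $p>p_*$. For $(t,y)\in\Gamma'$, let $\mathcal B_{t,y}$ be the event that $M_{t+1,t+1+t(v)}(y)\ge v-1$ when only paths staying within distance $\log^2T$ of $y$ are counted. These events are independent.

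The discarded paths have total mean weight at most $\exp(K\log T-\log^3T/K)$. So by (4.1) and (4.2), the common probability $\kappa$ of these events satisfies
$$T^{-o(1)}e^{-pv}\le\kappa\le Ke^{-p_*v}.$$
Apply Bonferroni's inequality to the events $\{L_{0,t}(0,y)\ge b\}\cap\mathcal B_{t,y}\cap\{E'\le2K_0\}$, with $E'$ from (3.5). This gives
$$\mathbb P(M^*\ge b+v-1-2K_0)\ge\tfrac12\kappa\,T^{1-o(1)}e^{-qb}-(\#\Gamma)^2\kappa^2.$$
The last term is negligible by the choice of $K_4$. Comparing with (4.1), and using the lower bound on $b$ in (4.3), we obtain
$$1\le\frac{p_*-q}q+(p-p_*)K_4.$$
Let $p\downarrow p_*$. Then $p_*\ge2q$ for every $q<1\wedge p_*$, which is impossible for $0<p_*<2$. Hence $p_*=0$. ∎

## 5. The sparse set under slow growth

We prove Proposition 3.8, and assume its hypotheses throughout. Write $\mathbb Q=\mathbb Q_T$.

### 5.1. Local estimates along the polymer

**Lemma 5.1.** *For $s>0$, $t\ge t_0$ and $s+t\le T$,*
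$$\mathbb E_{\mathbb Q}|X_{s+t}-X_s|\le C\sqrt{tD(t)},\qquad\mathbb E_{\mathbb Q}\,\ell_{s,s+t}(X_s,X_{s+t})^-\le D(t).$$

**Proof.** Put $f=W_{0,s}(0,\cdot)$, $g=\int W_{s+t,T}(\cdot,y)\,dy$ and $\ell=\ell_{s,s+t}$. Define
$$F^v=\log\iint f(x)P_t(y-x-tv)e^{\ell(x,y)}g(y),\qquad G=\log\iint f(x)P_{t/2}(y-x)g(y).$$
By (3.1), $\mathbb EF^v=a(T)$. By Jensen's inequality and translation invariance, $\mathbb EG\ge a(T-t)$. So (3.8) gives $\mathbb E(F^v-G)\le CD(t)$.

Since $P_t(z-tv)\ge\frac12e^{-t|v|^2}P_{t/2}(z)$, gluing gives $\mathbb E(F^v-G)^-\le1+t|v|^2+D(t)$. Therefore $\mathbb E|F^v-F^0|\le C(D(t)+t|v|^2)$. The first estimate now follows as in (3.3), with $|v|=\sqrt{D(t)/t}$.

Given the noise, $(X_s,X_{s+t})$ has law $e^\ell\nu/\nu(e^\ell)$, where $\nu\propto f(x)P_t(y-x)g(y)$ is independent of the slab $[s,s+t]$. Since $\ell^-$ decreases in $\ell$ while $e^\ell$ increases, $\nu(\ell^-e^\ell)\le\nu(\ell^-)\nu(e^\ell)$. This proves the second estimate. ∎

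### 5.2. A test in one window of scales

Let $A$ and $I\ge3$ be large absolute integers, and put $k=A^{I+1}$. The constants $c,C,c_2,C_1$ below do not depend on $A$ or $I$. We choose $K_2$ last, so that $k\le T$ and every error $K\log T$ is at most $d_0$. Define
$$d_i=A^id_0,\qquad\tau_i=\inf\{t\ge t_0:D(t)\ge d_i\}\wedge t_0e^{S/2},\qquad n_i=\log\frac{\tau_{i+I}}{\tau_i}-C_1\log\frac{\tau_i}{\tau_{i-1}},$$
with $C_1$ from (5.1) below. Always $D(\tau_i)\le d_i$.

Fix $i>3I$ with $n_i\ge n_*$, where $n_*=n_*(A,I)$ is large. Then $k\tau_i\le\tau_{i+I}$, so $\tau_i<t_0e^{S/2}$ and $\mathbb E|\ell_{\tau_i}|=d_i$. By (3.2), $\tau_i/\tau_{i-1}\ge A/4\ge4$.

**Step 1 (A loss occurs).** We claim that there is $\theta$ with
$$\tau_{i-1}\le\theta\le\tau_i(k\tau_i/\tau_{i-1})^{C_1},\qquad\mathbb EM_\theta^-\ge2b,\quad\text{where }b=c_2d_i. \tag{5.1}$$
Let $s=\tau_i-2\tau_{i-1}$, so that $D(ks)\le d_{i+I}=kd_{i-1}$. Let $\rho=Ck^2\sqrt{sd_{i-1}}$. By (3.2) and (3.3), with probability at least $1/2$,
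$$F_{ks}\ge-Ckd_{i-1}\qquad\text{and}\qquad\big\langle1_{\{\max_{j\le k}|X_{js}|\le\rho\}}\big\rangle_{ks}\ge\tfrac12.$$
On this event, $e^{F_{ks}}$ is at most $2(\pi\rho^2)^k$ times a product of $k$ copies of $e^{U_s(\rho)}$. Hence $\mathbb P(U_s(\rho)\ge-Cd_{i-1})\ge1/(2k)$.

Lemma 3.4 (2°), with $r=\tau_{i-1}$ and $d=d_{i-1}$, now gives
$$\mathbb P(\ell_{\tau_i}\ge-Cd_{i-1})\ge(k\tau_i/\tau_{i-1})^{-C}.$$
We have $\mathbb E\ell_{\tau_i}^-\ge d_i/2$, and $Cd_{i-1}\le d_i/4$ for large $A$. By Lemma 3.5 and (3.6),
$$\mathbb P(M_{\tau_i}\ge d_i/2)\ge(k\tau_i/\tau_{i-1})^{-C}.$$
Lemma 3.6 yields the upper bound on $\theta$ and the expectation bound in (5.1). For large $n_*$, it follows that $k\theta\le\tau_{i+I}$. Finally, $\theta\ge\tau_{i-1}$, because $m(\tau_{i-1})\le2d_{i-1}<2b$ for large $A$.

**Step 2 (The loss is rarely avoided).** Let $\kappa=\frac12\wedge\mathbb P(M_\theta\ge-b)$. If $\kappa>0$, Lemmas 3.5 and 3.6 give
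$$\lambda b\le12\,m\big(6\theta\kappa^{-C\lambda^2}\big)\qquad\text{for all }\lambda\ge1.$$
Since $m(\tau_{i+I})\le2A^Id_i$, the choice $\lambda=25A^I/c_2$ forces $6\theta\kappa^{-C\lambda^2}>\tau_{i+I}$. Also, $\log(\tau_{i+I}/\theta)\ge n_i-C_1\log k$. So for large $n_*$ there is $c_3=c_3(A,I)\in(0,1/2]$ with
$$\mathbb P(M_\theta\ge-b)\le e^{-2c_3n_i}. \tag{5.2}$$

Set $\alpha=\tau_{i-3I}$ and $\rho_i=C_2k\sqrt{\alpha d_{i-3I}}$, where $C_2$ is large in terms of the constant in Lemma 5.1. Define
$$\mathcal A_i=\Big\{\sup_{|x|\le\rho_i,\ |y|\le T^2}\log W_{\alpha,\theta}(x,y)\ge-b/2\Big\}.$$
Apart from an event of probability $1/T$ in the slab $[\alpha,\theta]$, Lemma 3.3 replaces a maximizer by its unit squares at cost $d_0$. We then glue to $\Box_0$ through the slab $[0,\alpha]$. With conditional probability at least $1/2$, this costs at most $Ck^2d_{i-3I}\le Cd_{i-1}$.

For large $A$, the total cost is at most $b/2$. By (5.2) and $n_i\le S/2$,
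$$\mathbb P(\mathcal A_i)\le2e^{-2c_3n_i}+1/T\le e^{-c_3n_i}. \tag{5.3}$$

**Step 3 (The polymer often avoids the loss).** Put $t=\theta-\alpha\ge t_0$, and write $V_s=\log W_{s,s+t}(X_s,X_{s+t})$. Fix $s>0$ with $s+kt\le T$. Since $kt\le\tau_{i+I}$, Lemma 5.1 gives, with $\mathbb Q$-probability at least $3/4$,
$$\log W_{s,s+kt}(X_s,X_{s+kt})\ge-Cd_{i+I}=-Ckd_{i-1}.$$
Given the noise and these two endpoints, the points $X_{s+jt}$, $0<j<k$, have Lebesgue density
$$\exp\Big(\sum_{j=0}^{k-1}V_{s+jt}\Big)\Big/W_{s,s+kt}(X_s,X_{s+kt}).$$
By (3.3), they lie in the ball of radius $T^2$, apart from probability $Kk/T$. On that event the density is at least $T^{-5k}$, apart from probability $1/T$.

Thus, with probability at least $1/2$, some $j$ satisfies $V_{s+jt}\ge-Cd_{i-1}\ge-b/2$. Consequently,
$$\sum_{j=0}^{k-1}\mathbb Q(V_{s+jt}\ge-b/2)\ge\frac12.$$
Since $kt\le4Te^{-S/2}$, averaging gives
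$$\frac2T\int_0^{T/2}\mathbb Q(V_{s+\alpha}\ge-b/2)\,ds\ge\frac1{3k}.$$
By Lemma 5.1 and the choice of $C_2$, $\mathbb Q(|X_{s+\alpha}-X_s|>\rho_i/2)\le1/(20k)$. Also, $\mathbb Q(|X_{s+\theta}-X_s|>T^2/2)\le K/T$, and $\sqrt{t_0d_0}\le\frac12(\rho_i\wedge T^2)$. Therefore
$$\frac2T\int_0^{T/2}\mathbb Q\big(\mathcal A_i(s,z)\text{ holds whenever }|z-X_s|\le\sqrt{t_0d_0}\big)\,ds\ge\frac1{4k}. \tag{5.4}$$

### 5.3. End of the proof of Proposition 3.8

Fix $I\ge2C_1+8$ and $A_1=A^{4I}$, and write $x_i=\log(\tau_i/t_0)$. Let $i_*$ be the last index with $x_i<S/2$. By (3.9), $x_{4I}\le\varepsilon_1S$ and $4I\le i_*\le\varepsilon_1S$. Telescoping gives
$$\sum_{i=3I+1}^{i_*}n_i\ge I\big(\tfrac12-\varepsilon_1\big)S-\tfrac12C_1S\ge2S.$$
If $\varepsilon_1\le1/n_*$, the indices with $n_i<n_*$ contribute at most $S$. Among the other indices, choose a residue class $J$ modulo $4I$ with
$$\Sigma=\sum_{i\in J}n_i\ge\frac S{4I}.$$
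The event $\mathcal A_i$ is determined by the slab $[\tau_{i-3I},\tau_{i+I}]$, so the events $\mathcal A_i$, $i\in J$, are independent. Define
$$\mathcal A=\Big\{\sum_{i\in J}n_i1_{\mathcal A_i}\ge\frac\Sigma{8k}\Big\}.$$
By (5.3), $\mathbb E\exp(c_3n_i1_{\mathcal A_i})\le2$. Markov's inequality gives
$$\mathbb P(\mathcal A)\le2^{\varepsilon_1S}\exp\Big(-\frac{c_3S}{32Ik}\Big).$$
For a sufficiently small absolute $\varepsilon_1$, this is at most $e^{-c_1S}$ with an absolute $c_1\in(0,1/(8k)]$.

Finally, weight the indicators of the events in (5.4) by $n_i$ and sum over $i\in J$. The sum is at most $\Sigma$. Its mean, under $\mathbb Q$ and with $s$ uniform on $[0,T/2]$, is at least $\Sigma/(4k)$. It is therefore at least $\Sigma/(8k)$ with probability at least $1/(8k)\ge c_1$. In that case $\mathcal A(s,z)$ holds whenever $|z-X_s|\le\sqrt{t_0d_0}$, as required. ∎
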